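\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Prob}{\operatorname{Prob}}

\begin{document}
\title[Sections of fiber bundles over surfaces]{Sections of fiber bundles over surfaces: infinite fiber groups and the sharp genus bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Turaev decided when a fibration over an oriented surface has a section, assuming that the fundamental group of the fiber is finite. We allow this group to be a finitely generated profinite or virtually abelian group. If the monodromy group has $d$ generators and the genus exceeds $d$, then the only obstruction to a section is homological. This bound is optimal for every $d\geq 2$. As a consequence, the largest commutator width of a finite group with $d\geq2$ generators is exactly $d+1$.
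\end{abstract}
\maketitle

\section{Introduction}\label{int}

Let $W$ be a compact connected oriented surface of genus $g\geq 1$ with $m\geq 0$ boundary circles. Consider a Serre fibration $p:E\to W$ with path-connected fiber $F$, and a section $s_\partial$ of $p$ over $\partial W$. We ask whether $s_\partial$ extends to a section over $W$, and in how many ways. For $m=0$ these are questions about all sections of $p$.

Put $\pi=\pi_1(W)$, $\pi'=\pi_1(E)$ and $\Phi=\pi_1(F)$, so that $\pi'/\Phi=\pi$. The section $s_\partial$ lifts the classes $x_1,\dots,x_m\in\pi$ of the boundary circles to elements $\gamma_1,\dots,\gamma_m\in \pi'$, defined up to conjugation by $\Phi$. Let $\mathcal S(p,s_\partial)$ be the set of pointed extensions of $s_\partial$, taken up to modifications inside small disks. For finite $\Phi$, Turaev \cite[Theorems 1.1 and 1.2]{Tu1} proved that
\begin{equation}\label{tur}
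|\mathcal S(p,s_\partial)|=|\Phi|^{1-\chi(W)}\,T,\qquad
T=\sum_{\rho}(\dim\rho)^{\chi(W)}\,\zeta^{\rho,\gamma}([W,\partial W])\prod_{j=1}^m t_\rho(\gamma_j).
\end{equation}
Thus $s_\partial$ extends exactly when $T\neq0$. The sum is over the $\pi$-invariant irreducible complex representations of $\Phi$. The classes $\zeta^{\rho,\gamma}\in H^2(W,\partial W;\CC^*)$ and the numbers $t_\rho(\gamma_j)\in\{0,1\}$ are defined in \cite[Section 2]{Tu1}; we shall not need their definitions. In the same paper Turaev asks for a version of these results for infinite $\Phi$.

A necessary condition for extending $s_\partial$ is the vanishing of the {\it homological obstruction} $o\in\Phi/[\Phi,\pi']$, see Section \ref{frames}. For closed $W$, the equality $o=0$ means that $p_*:H_2(E;\ZZ)\to H_2(W;\ZZ)$ is onto. For $m\geq1$, it means that $s_\partial(\partial W)$ is null-homologous in $E$. For closed $W$ and finite $\Phi$, Turaev \cite{Tu2} showed that this condition is sufficient if $\Phi$ is abelian or $4^g\geq|[\Phi,\pi']|$. A bound of this kind does not survive the passage to infinite groups. Our main result is a bound in which no group order appears.

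Let $\mathcal N$ be the set of subgroups of finite index in $\Phi$ that are normal in $\pi'$. For $N\in\mathcal N$, let $T_N$ be the sum in (\ref{tur}) formed from the extension $\pi'/N\to\pi$. Let $d(p)\leq\infty$ be the least $d$ such that, for all $N\in \mathcal N$, the image of $\pi'$ in $\Aut(\Phi/N)$ can be generated by $d$ elements. This number is at most the number of generators of the {\it monodromy group}, that is, of the image of $\pi'$ in $\Aut\Phi$. In particular, $d(p)\leq d_1+d_2$ if $\Phi$ has $d_1$ generators and the image of $\pi$ in $\Out\Phi$ has $d_2$ generators. When $\Phi$ is profinite, its generators are understood topologically, we let $\pi'$ act continuously, and we take only open $N$. (For finitely generated $\Phi$, the last two conditions are automatic by \cite{NS1}.)

\begin{theor}\label{t1}
Let $\Phi$ be a finite group, a finitely generated virtually abelian group, or a finitely generated profinite group.

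{\rm (a)} The section $s_\partial$ extends to $W$ if and only if $T_N\neq0$ for all $N\in\mathcal N$.

{\rm (b)} If $g>d(p)$, then $s_\partial$ extends to $W$ if and only if $o=0$.
\end{theor}

For finite $\Phi$, part (a) is Turaev's criterion, and the other cases of (a) follow from it by short arguments. The substance of the theorem is part (b), which is new already for finite groups. It rests on the following estimate, valid with no assumption on $\Phi$.

\begin{theor}\label{t2}
If $g>d(p)$ and $o=0$, then $T_N\geq|\Phi:N|^{-1}$ for all $N\in\mathcal N$. In particular, if $\Phi$ is finite and $g>d(p)$, then $\mathcal S(p,s_\partial)$ is empty for $o\neq0$, while for $o=0$,
$$|\mathcal S(p,s_\partial)|\geq|\Phi|^{-\chi(W)}.$$
\end{theor}

The condition on the genus cannot be weakened.

\begin{theor}\label{t3}
For every $d\geq2$ there is a fibration over the closed oriented surface of genus $d$ such that $\Phi$ is finite, the monodromy group is generated by $d$ elements, $o=0$, and there are no sections.
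\end{theor}

Nor can the other hypotheses of Theorem \ref{t1} be dropped. The number $d(p)$ cannot be replaced by any function of the number of generators of $\Phi$ (Section \ref{dih}), and both parts of the theorem fail when $\Phi$ is a free group (Section \ref{free}). We do not determine all discrete groups for which the theorem holds, and we do not treat non-orientable surfaces.

Here is an application to group theory.

\begin{theor}\label{t4}
Let $H$ be a normal subgroup of a finite group $G$ generated by $d$ elements. Every element of $[G,H]$ is a product of $d+1$ commutators $[a,b]$ with $a\in G$, $b\in H$. For every $d\geq2$ there is a finite group $G$ generated by $d$ elements in which some element of $[G,G]$ is not a product of $d$ commutators.
\end{theor}

The existence of a bound depending only on $d$ is a theorem of Nikolov and Segal \cite[Theorem 1.7]{NS1}; the soluble case is due to Segal \cite{Se}. The bound in \cite{NS1} is $12d^3+O(d^2)$, and we know of no better general bound in the literature; see also \cite{NS2}. By compactness, Theorem \ref{t4} shows that the free profinite group of rank $d\geq2$ has commutator width exactly $d+1$.

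The proof of Theorem \ref{t2} runs as follows. We construct, by induction on the order of the fiber group, sections which map $\pi$ {\it onto} the monodromy group. At each step we estimate the number of all lifts of such a section, and the number of lifts that lose this property. This scheme, including the use of quasi-minimal normal subgroups, comes from \cite{Se} and \cite{NS1}. The new point is to make the estimates by a formula of type (\ref{tur}). Only invariant representations occur in it, and a quasi-minimal subgroup has very few of them. Character sums were used in a similar way by Liebeck and Shalev \cite{LiS} to map surface groups onto simple groups. Like the proofs in \cite{NS1}, our proof depends on the classification of finite simple groups. Theorem \ref{t3} comes from the sign of a Gauss sum.

Throughout the paper, $[a,b]=aba^{-1}b^{-1}$. A random element of a finite set is uniformly distributed, and $\EE$ denotes the mean value.

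\section{Frames and character sums}

In this section $\Gamma$ is an extension of $\pi$ with kernel $\Phi$, and $\gamma_1,\dots,\gamma_m\in\Gamma$ are lifts of $x_1,\dots,x_m$. All such data arise from fibrations with fiber $K(\Phi,1)$.

\subsection{Frames}\label{frames}
For a tuple $y=(a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_m)$ of elements of a group, set
$$r(y)=[a_1,b_1]\cdots[a_g,b_g]\,c_1\cdots c_m .$$
After numbering the boundary circles suitably, we can complete $x_1,\dots,x_m$ to a standard system of $2g+m$ generators of $\pi$ with the single relation $r=1$. A {\it frame} is a lift $y$ of this system to $\Gamma$ in which each $c_j$ is $\Phi$-conjugate to $\gamma_j$. Then $r(y)\in\Phi$, and we call $y$ {\it flat} if $r(y)=1$. The group $\Phi^{2g+m}$ acts transitively on the frames: for $e=(\alpha_1,\beta_1,\dots,\alpha_g,\beta_g,u_1,\dots,u_m)$,
$$ey=(\alpha_1a_1,\beta_1b_1,\dots,\alpha_ga_g,\beta_gb_g,\,u_1c_1u_1^{-1},\dots,u_mc_mu_m^{-1}).$$

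Flat frames are the same as splittings $s:\pi\to\Gamma$ such that each $s(x_j)$ is $\Phi$-conjugate to $\gamma_j$. We call such splittings {\it admissible}. For $\Gamma=\pi'$ and any frame $y$, the set $\mathcal S(p,s_\partial)$ is in bijection with the set of $e$ such that $ey$ is flat; see \cite[Section 5.2]{Tu1}, where this step does not use the finiteness of $\Phi$. So for finite $\Phi$, Formula (\ref{tur}) says that
\begin{equation}\label{Tprob}
T=|\Phi|\,\Prob(r(ey)=1).
\end{equation}

The class $o$ of $r(y)$ in $\Phi/[\Phi,\Gamma]$ does not depend on the frame $y$. It vanishes if there is a flat frame. The descriptions of the condition $o=0$ given in Section \ref{int} follow from the exact sequence
$$H_2(E)\to H_2(W)\to\Phi/[\Phi,\pi']\to H_1(E).$$
Indeed, for $m=0$ the class $[W]$ maps to $\pm o$. For $m\geq1$ we have $H_2(W)=0$, and $o$ maps to the class of $s_\partial(\partial W)$.

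\subsection{Two estimates}
Part (a) of the next lemma is essentially contained in (\ref{tur}). We give a direct proof, which also yields (b).

\begin{lemma}\label{char}
Let $Q$ be a finite normal subgroup of a group $\Delta$, let $y\in\Delta^{2g+m}$ satisfy $r(y)\in Q$, and let $e\in Q^{2g+m}$ be random.

{\rm (a)} We have $\big|\,|Q|\Prob(r(ey)=1)-1\big|\leq\sum_\rho(\dim\rho)^{2-2g}$, where $\rho$ runs over the classes of nontrivial irreducible representations of $Q$ fixed by all entries of $y$.

{\rm (b)} If $g\geq2$ and $\Omega\subset Q^2$, then
$$|Q|\Prob\big(r(ey)=1,\ (\beta_1,\beta_2)\in\Omega\big)\geq |\Omega|/|Q|^2-\sum_{\rho}(\dim\rho)^{3-2g},$$
where $\rho$ runs over all classes of nontrivial irreducible representations of $Q$.
\end{lemma}

\begin{proof}
The function $\sum_\rho\dim\rho\cdot\Tr\rho$ equals $|Q|$ at $1$ and vanishes elsewhere. We evaluate it at $r(ey)$ and average. The trivial representation gives the main terms. Fix a nontrivial irreducible unitary representation $\rho$ of dimension $n$. Writing ${}^th=tht^{-1}$, we have
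\begin{equation}\label{expand}
[\alpha a,\beta b]=\alpha\cdot{}^{a}\beta\cdot{}^{aba^{-1}}\alpha^{-1}\cdot{}^{[a,b]}\beta^{-1}\cdot[a,b],
\qquad ucu^{-1}=u\cdot{}^cu^{-1}\cdot c .
\end{equation}
Hence $\rho(r(ey))=A_1\cdots A_g\,B_1\cdots B_m\,\rho(r(y))$ with independent factors
$$A_i=\sigma_{i1}(\alpha_i)\,\sigma_{i2}(\beta_i)\,\sigma_{i3}(\alpha_i)^{-1}\sigma_{i4}(\beta_i)^{-1},\qquad
B_j=\tau_{j1}(u_j)\,\tau_{j2}(u_j)^{-1}.$$
Each $\sigma$ and $\tau$ is a representation $h\mapsto\rho({}^{vt}h)$. Here $v$ is the part of the product $r(y)$ preceding $[a_i,b_i]$ or $c_j$, and $t=1,\,a_i,\,a_ib_ia_i^{-1},\,[a_i,b_i]$ or $t=1,\,c_j$, respectively.

Let $\sigma,\sigma'$ be irreducible unitary representations on $\CC^n$ and let $Y$ be a matrix. If $\sigma=U\sigma'U^{-1}$ with $U$ unitary, then the Schur orthogonality relations give
\begin{equation}\label{schur}
\EE\,\sigma(h)Y\sigma'(h)^{-1}=\frac{\Tr(U^{-1}Y)}{n}\,U,\qquad
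\EE\,\Tr(Y\sigma(h))\,\sigma'(h)^{-1}=\frac{U^{-1}YU}{n}.
\end{equation}
Both means vanish if $\sigma\not\cong\sigma'$. Also, $\EE\,|\Tr(Y\sigma(h))|^2=\Tr(YY^*)/n\leq\|Y\|^2$, where $\|Y\|$ is the operator norm.

Averaging over $\alpha_i$ and then over $\beta_i$, we find that $\|\EE A_i\|\leq n^{-2}$, and that $\EE A_i=0$ unless $\sigma_{i1}\cong\sigma_{i3}$ and $\sigma_{i2}\cong\sigma_{i4}$. If $v$ fixes the class of $\rho$, these conditions say that so do $a_ib_ia_i^{-1}$ and $[a_i,b_i]a_i^{-1}=(a_ib_ia_i^{-1})(a_ib_i)^{-1}$, and therefore $a_i$ and $b_i$. Similarly $\|\EE B_j\|\leq1$, and if $v$ fixes the class of $\rho$, then $\EE B_j=0$ unless $c_j$ fixes it. Going from left to right, we see that $\rho$ contributes zero unless it is fixed by all entries of $y$. Its contribution has absolute value at most $n\cdot n\cdot n^{-2g}$. This proves (a).

For (b), average $n\Tr\rho(r(ey))$ over all variables except $\beta_1,\beta_2$. The result is zero or has the form
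$$n^{3-2g}\,\prod_{i=1}^2\Tr\big(U_i^{-1}\sigma_{i2}(\beta_i)\big)\cdot
\Tr\big(U_1\sigma_{14}(\beta_1)^{-1}U_2\sigma_{24}(\beta_2)^{-1}Y\big),$$
where $U_1,U_2,Y$ are constant matrices of norm at most $1$. The product of the first two traces has mean square at most $1$, and so has the last trace. By the Cauchy--Schwarz inequality, the mean absolute value of the expression is at most $n^{3-2g}$.
\end{proof}

\subsection{Passage to a covering}
Suppose that $\Phi=Q_1\times\dots\times Q_k$ is finite and that $\Gamma$ permutes the factors transitively. The stabilizer $\pi^*\subset\pi$ of $Q_1$ is the fundamental group of a $k$-sheeted covering $W^*$ of $W$, whose genus is at least $g$. The group $\Gamma^*=N_\Gamma(Q_1)/Q_2\cdots Q_k$ is an extension of $\pi^*$ with kernel $Q_1$. A splitting $s$ of $\Gamma$ induces a splitting $s^*$ of $\Gamma^*$. The following is the non-abelian Shapiro lemma (cf.\ \cite{St}) with boundary conditions.

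\begin{lemma}\label{shap}
There are lifts to $\Gamma^*$ of the boundary classes of $W^*$ such that $s\mapsto s^*$ maps the admissible splittings of $\Gamma$ onto those of $\Gamma^*$, with all fibers of the same size.
\end{lemma}

\begin{proof}
Choose $t_i\in\Gamma$ conjugating $Q_1$ to $Q_i$, with $t_1=1$. For $h\in\Gamma$, let $h_i\in\Gamma^*$ be the class of $t_{h(i)}^{-1}ht_i$. Then $(hh')_i=h_{h'(i)}h'_i$. As $h$ runs over a coset of $\Phi$, the tuple $(h_1,\dots,h_k)$ runs once over a product of $k$ cosets of $Q_1$.

Let $\mathcal G$ be the groupoid of the action of $\pi$ on $\{1,\dots,k\}$, that is, the fundamental groupoid of $W^*$ on $k$ points. The elements $h_i$, reduced modulo $Q_1$, define a functor $\mathcal G\to\pi^*$. By the previous paragraph, the splittings $s$ correspond bijectively to the lifts of this functor to $\Gamma^*$. Since $\mathcal G$ is connected, such a lift amounts to an arbitrary splitting $s^*$ together with arbitrary lifts for $k-1$ chosen arrows $1\to i$. Thus $s\mapsto s^*$ is onto, with fibers of size $|Q_1|^{k-1}$.

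The $\Phi$-conjugacy class of a lift $h$ of $x_j$ determines, and is determined by, the $Q_1$-conjugacy classes of the products of the $h_i$ around the cycles of $x_j$. These cycles are the boundary circles of $W^*$ over the $j$-th boundary circle of $W$. Transport of a $Q_1$-conjugacy class along an arrow of $\mathcal G$ does not depend on the lift of the arrow. So $s$ is admissible exactly when $s^*$ sends the boundary classes of $W^*$ into prescribed $Q_1$-conjugacy classes.
\end{proof}

\section{Finite simple groups}\label{simple}

In this section $S$ is a non-abelian finite simple group and $\widetilde S$ is its universal central extension. We collect all the consequences of the classification used in the proof of Theorem \ref{t2}.

\subsection{Known results}\label{known}
Since $S$ has two generators, $|\Aut S|\leq|S|^2$. The list of Schur multipliers \cite{At} shows that $|Z(\widetilde S)|\leq|S|/30$. We also need the following fact.

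\smallskip
$(*)$ {\it For any $a,b\in\Aut S$ and random $\alpha,\beta\in S$, the group $\langle\alpha a,\beta b\rangle$ contains $S$ with probability at least $53/90$.}
\smallskip

Indeed, $L=\langle S,a,b\rangle$ has two generators by \cite{DVL}. By \cite{MQR} (see also \cite{DL}), at least $53/90$ of the pairs generating such a group $L$ modulo $S$ generate $L$. By Gasch\"utz's lemma, this proportion is the same over every generating pair of $L/S$.

\subsection{Character degrees}
Asymptotic versions of the next lemma are in \cite{LiS}. We need a bound without exceptions.

\begin{lemma}\label{zeta}
The sum $\eta=\sum_{\rho}(\dim\rho)^{-3}$ over the nontrivial irreducible representations of $\widetilde S$ is at most $1/2$. Consequently, $\sum_{\rho}(\dim\rho)^{-4}\leq1/4$.
\end{lemma}

\begin{proof}
Let $D\geq2$ be the least dimension of a nontrivial representation of $\widetilde S$, and let $k(\cdot)$ denote the number of conjugacy classes. Set $c=|Z(\widetilde S)|\,k(S)$. Then $\eta\leq k(\widetilde S)/D^3\leq c/D^3$.

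Let $S$ be of Lie type, coming from an algebraic group of rank $l$ with parameter $q$. (For the Suzuki and Ree groups, $q^2$ is the order of the field.) Suppose that $q^l>27$ and $S\neq U_6(2),\,{}^2E_6(2)$. Then $\widetilde S$ is the finite group of simply connected type. We have $k(\widetilde S)\leq27.2\,q^l$ by \cite[Theorem 1.1]{FG} and $D\geq(q^l-1)/2$ by \cite{LaS}. Hence $\eta\leq27.2\cdot28\cdot8/27^3<1/2$.

Let $S=A_n$ with $n\geq14$, so that $D\geq13$. For a partition $\lambda$ of $n$ set $t=n-\max(\lambda_1,\lambda'_1)$. Removing a box lowers $t$ by at most $1$, and if $t\geq1$ there are at least two ways to remove two boxes in succession. By the branching rule and induction, the corresponding representation of the symmetric group has dimension at least $2^{t/2}$. Let $P$ be the partition function. The partitions with a given $t\geq 1$ yield at most $2P(t)$ irreducible representations of $A_n$, each of dimension at least $2^{t/2-1}$. There are at most $k(A_n)\leq2P(n)$ faithful irreducible representations of $\widetilde S$, and by Schur's classical result their dimensions are at least $2^{(n-3)/2}$. Now $P(1)+\dots+P(9)=96$, and $P(t)\leq(5/3)^t$ because $P(t)\leq P(t-1)+P(t-2)$. With $\kappa=(5/3)\,2^{-3/2}<0.59$ we obtain
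$$\eta\leq 192/13^3+16\sum_{t\geq10}\kappa^t+2^{11/2}\kappa^{14}<0.09+0.2+0.03 .$$

The remaining groups are finite in number, and their character tables are in \cite{At}. These give $c/D^3\leq1/2$ with six exceptions. For $A_5$ the dimensions are $2,2,3,3,4,4,5,6$, so $\eta<0.37$. For $A_6$, $A_7$, $U_4(2)$ we have $c\leq54$, and the dimensions below $6$ are among $3,3,3,3,4,4,5,5$. So $\eta<0.2+54/6^3=0.45$. For $L_3(4)$ and $U_4(3)$ we have $c\leq720$ and $D=6$, and at most $24$ of the dimensions are below $15$. So $\eta\leq24/6^3+720/15^3<0.33$.
\end{proof}

\section{Reduction of Theorems \ref{t1} and \ref{t2} to a lemma}

\subsection{The main lemma}
Given an epimorphism $\theta:\Gamma\to G$, we call a frame {\it full} if the images of its entries generate $G$.

\begin{lemma}\label{key}
Let $\Gamma$ be an extension of $\pi$ with finite kernel $\Phi$, and let $y$ be a frame with $r(y)\in[\Phi,\Gamma]$. Let $\theta:\Gamma\to G$ be an epimorphism whose kernel centralizes $\Phi$, where $G$ is a finite group generated by $d<g$ elements. Then for random $e\in\Phi^{2g+m}$, the frame $ey$ is flat and full with probability at least $|\Phi|^{-2}$.
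\end{lemma}

The proof occupies Section \ref{proofkey}.

\subsection{Proof of Theorem \ref{t2}}
Apply Lemma \ref{key} to $\Gamma=\pi'/N$ and its image $G$ in $\Aut(\Phi/N)$. By (\ref{Tprob}), $T_N\geq|\Phi:N|^{-1}$. For finite $\Phi$, take $N=1$ and use (\ref{tur}). \qed

\subsection{Proof of Theorem \ref{t1}}
Part (b) follows from (a) and Theorem \ref{t2}. To prove (a), fix a frame $y$ and let $R=\{r(ey)\mid e\in\Phi^{2g+m}\}\subset\Phi$. The section $s_\partial$ extends if and only if $1\in R$. By (\ref{Tprob}), $T_N\neq0$ if and only if $R$ meets $N$. So we must show that if $1\notin R$, then $R$ misses some $N\in\mathcal N$.

Let $\Phi$ be finite or finitely generated profinite. By (\ref{expand}), $r(ey)$ is continuous in $e$, so $R$ is compact. The open characteristic subgroups form a base of neighborhoods of $1$, and one of them misses $R$.

Let $\Phi$ be finitely generated and virtually abelian. Choose a characteristic abelian subgroup $A$ of finite index. The frames form finitely many orbits of $A^{2g+m}$. By (\ref{expand}), the values of $r$ on each orbit form a coset of a subgroup of $A$. Hence $R\cap A$ is a finite union of such cosets. Every subgroup of the finitely generated abelian group $A$ is an intersection of subgroups of finite index. Therefore $R$ misses $\{a^n\mid a\in A\}\in\mathcal N$ for some $n\geq1$. \qed

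\section{Proof of Lemma \ref{key}}\label{proofkey}

\subsection{Preliminaries}\label{prel}
For a normal subgroup $Z$ of $\Gamma$, set $Z_1=Z$ and $Z_{i+1}=[Z_i,\Gamma]$. We call $Z$ {\it hypercentral} if $Z_i=1$ for some $i$. A normal subgroup $Q$ of $\Gamma$ is {\it quasi-minimal} if it is minimal subject to $Q=[Q,\Gamma]\neq1$.

It is enough to prove the lemma when $\Phi$ is hypercentral or quasi-minimal. To see this, use induction on $|\Phi|$. If $\Phi$ is not hypercentral, it contains a quasi-minimal subgroup $Q$. The induction hypothesis applies to $\Gamma/Q\to G/\theta(Q)$. So, with probability at least $|\Phi/Q|^{-2}$, the frame $y'=ey$ is flat and full modulo $Q$. For such $y'$, the group $\Delta$ generated by $Q$ and the entries of $y'$ is an extension of $\pi$ with kernel $Q$, and $\theta(\Delta)=G$. The groups $\Delta$ and $\Gamma$ induce the same automorphisms of $Q$. Thus $Q$ is quasi-minimal in $\Delta$, and $r(y')\in Q=[Q,\Delta]$. By the quasi-minimal case, $e'y'$ is flat and full with probability at least $|Q|^{-2}$ for random $e'\in Q^{2g+m}$. Since $e'e$ is uniformly distributed, the lemma follows.

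Let $\mathcal K$ be the set of maximal subgroups of $\Gamma$ that contain $\Ker\theta$ and do not contain $\Phi$. The entries of a frame generate $\Gamma$ modulo $\Phi$. So a frame that is not full lies in some $K\in\mathcal K$. Each $K\in\mathcal K$ satisfies $K\Phi=\Gamma$. We use three observations.

(i) {\it The frame $ey$ lies in $K$ with probability at most $|\Phi:K\cap\Phi|^{-2g}$.} It suffices to look at its first $2g$ entries.

(ii) {\it For a normal subgroup $Z\subset\Phi$ of $\Gamma$, at most $|\Phi:Z|^d$ groups $K\in\mathcal K$ satisfy $K\cap\Phi=Z$.} Choose $h_1,\dots,h_d\in\Gamma$ whose images generate $G$. Such a $K$ meets each $h_i\Phi$ in one coset of $Z$. These cosets, $Z$ and $\Ker\theta$ generate a subgroup $K_0\subset K$ with $K_0\Phi=\Gamma$ and $K_0\supset K\cap\Phi$. So they generate $K$.

(iii) {\it If $K\in\mathcal K$ does not contain a hypercentral subgroup $Z$, then $K\supset[\Gamma,\Gamma]$.} Take the last $i$ with $Z_i\not\subset K$. Then $\Gamma=KZ_i$ and $[Z_i,\Gamma]\subset K$, so $K$ is normal with abelian quotient.

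\subsection{The hypercentral case}
Let $V$ be the quotient of $G/[G,G]$ by the images of $c_1,\dots,c_m$. Let $V_0$ be the image of $\Phi$ in $V$, and let $U=V/V_0$. The natural epimorphism $\pi\to U$ factors through the symplectic lattice $\ZZ^{2g}$, the first homology of the surface obtained by capping off $\partial W$.

We first arrange that $b_1,\dots,b_g$ generate $U$. For a prime $\ell$ dividing $|U|$, the kernel of $\FF_\ell^{2g}\to U/\ell U$ has codimension at most $d$, so it contains a subspace $J$ of dimension $g$. Such a subspace has a Lagrangian complement. Indeed, put $I=J\cap J^\perp$ and write $J=I\oplus J_0$, $J^\perp=I\oplus J_1$. The spaces $J_0,J_1$ are non-degenerate and have equal dimension. Take the sum of the graph of an isomorphism $J_1\to J_0$ reversing the sign of the form and of a Lagrangian complement to $I$ in $(J_0\oplus J_1)^\perp$. This Lagrangian maps onto $U/\ell U$.

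The group $Sp_{2g}(\ZZ)$ maps onto $\prod_\ell Sp_{2g}(\FF_\ell)$, and its elements are realized by homeomorphisms of $W$ supported on the handles. So we can choose the standard generators of $\pi$, keeping $x_1,\dots,x_m$, so that $b_1,\dots,b_g$ generate $U$. This does not change the probability in the lemma, which depends only on the number of admissible splittings $s$ with $\theta s$ onto.

Put $v=\dim V/\ell V$ and $u=\dim U/\ell U$ for any prime $\ell$. The elements $\beta_1b_1,\dots,\beta_gb_g$ span $V/\ell V$ with probability $\prod_{i=u}^{v-1}(1-\ell^{i-g})\geq\ell^{u-v}$. These events are independent for different primes. Hence the $\beta_ib_i$ generate $V$ with probability at least $|V_0|^{-1}\geq|\Phi|^{-1}$.

Fix such $\beta_i$ and rename $\beta_ib_i$ as $b_i$. From now on let $e$ be random subject to $\beta_1=\dots=\beta_g=1$. The $b_i$ and $c_j$ generate $G/[G,G]$, so every $ey$ is full by (iii). It remains to show that $r(ey)$ is uniformly distributed on $\Phi_2=[\Phi,\Gamma]$. This is Stroud's argument, cf.\ \cite[Section 1]{NS2}. Suppose that $r(ey)$ is uniform modulo $\Phi_i$, which is clear for $i=2$. Let $e'$ be an independent random tuple of the same form with entries $\alpha'_l,u'_j\in\Phi_{i-1}$. The commutator map $\Phi_{i-1}\times\Gamma\to\Phi_i/\Phi_{i+1}$ is bimultiplicative, and depends on the second variable only through its image in $G/[G,G]$. Therefore
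$$r(e'ey)\equiv r(ey)\prod_{l=1}^g[\alpha'_l,b_l]\prod_{j=1}^m[u'_j,c_j]\pmod{\Phi_{i+1}},$$
and the correction factor, as a function of $e'$, is a homomorphism onto $\Phi_i/\Phi_{i+1}$. Since $e'e$ is distributed like $e$, we conclude that $r(ey)$ is uniform modulo $\Phi_{i+1}$. This completes the hypercentral case.

\subsection{Quasi-minimal subgroups}
Assume from now on that $\Phi$ is quasi-minimal. Every normal subgroup of $\Gamma$ properly contained in $\Phi$ is hypercentral. So is the product $Z$ of all these subgroups. Thus $Z\neq\Phi$, and $M=\Phi/Z$ is a minimal normal subgroup of $\Gamma/Z$. The group $\Phi$ lies in every term of the lower central series of $\Gamma$, and the $i$-th term of this series centralizes the $i$-th center of $\Gamma$. Hence $Z$ is central in $\Phi$.

\subsection{The case of abelian $M$}
Here $M$ is a nontrivial simple $G$-module, so $|M|\geq3$. Put $\nu=|Z:[Z,\Gamma]|$. We claim that
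\begin{equation}\label{nu}
\nu\leq|M|^d/2 .
\end{equation}
Let $\overline\Phi=\Phi/[Z,\Gamma]$ and let $A$ be its abelianization. If $h_1,\dots,h_d$ generate $G$, then $A=[A,G]=\sum_i(h_i-1)A$. Each map $h_i-1$ kills the image of $Z$ and so factors through $M$. Thus $|A|\leq|M|^d$. Next, a character of $[\overline\Phi,\overline\Phi]$ is determined by its composition with the commutator map. This composition is a $G$-invariant alternating bicharacter $B$ of $M$. Fix a nonzero $v\in M$. As the orbit of $v$ generates $M$, the form $B$ is determined by $B(v,\cdot)$, which is a character of $M/\langle v\rangle$. Hence $|[\overline\Phi,\overline\Phi]|\leq|M|/2$. Since $\nu=|\overline\Phi|/|M|$, we get (\ref{nu}).

Let $\rho$ be a nontrivial $\Gamma$-invariant irreducible representation of $\Phi$. The group $Z$ acts in it by a character $\lambda$ of $Z/[Z,\Gamma]$. The radical of the form $\lambda([\cdot,\cdot])$ on $M$ is a submodule. If it were $M$, then $\rho$ would be an invariant linear character, trivial on $[\Phi,\Gamma]=\Phi$. So the form is non-degenerate. Then $\Tr\rho$ vanishes outside $Z$, the representation $\rho$ is determined by $\lambda$, and $(\dim\rho)^2=|M|$. By Lemma \ref{char}(a) and (\ref{nu}),
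$$|\Phi|\Prob(ey\text{ is flat})\geq1-\nu|M|^{1-g}\geq1/2 .$$

Let $K\in\mathcal K$. Since $\Phi\subset[\Gamma,\Gamma]$, observation (iii) gives $K\supset Z$. As $M$ is simple, $K\cap\Phi=Z$. Whether $ey$ lies in $K$ depends only on $e$ modulo $Z$. Given $e$ modulo $Z$, the probability that $ey$ is flat is at most $\nu/|Z|$. This is clear if $r(ey)\notin Z$. Otherwise it follows from Lemma \ref{char}(a) for $Q=Z$, because the entries of a frame generate the image of $\Gamma$ in $\Aut Z$. By (i), (ii) and (\ref{nu}),
$$|\Phi|\Prob(ey\text{ is flat and not full})\leq|M|^{d-2g+1}\,\nu\leq|M|^{2d-2g+1}/2\leq1/6 .$$
So $ey$ is flat and full with probability at least $1/(3|\Phi|)\geq|\Phi|^{-2}$.

\subsection{The case of non-abelian $M$}
Now $M=S^k$ for a non-abelian simple group $S$, and $\Gamma$ permutes the factors transitively. The group $G$ is not abelian, so $d\geq2$ and $g\geq3$. The group $[\Phi,\Phi]$ is not contained in $Z$, so $\Phi$ is perfect. Its universal central extension is $\widetilde\Phi=\widetilde S^k$. Let $C$ be the kernel of $\widetilde\Phi\to\Phi$.

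We first replace $\Phi$ by $\widetilde\Phi$. Automorphisms of $\Phi$ lift uniquely to $\widetilde\Phi$, which gives a homomorphism $\pi\to\Out\widetilde\Phi$. The group $\pi$ has cohomological dimension at most $2$. By the Eilenberg--MacLane theory of extensions, this homomorphism is therefore realized by an extension $\widetilde\Gamma$ of $\pi$. The extensions $\widetilde\Gamma/C$ and $\Gamma$ differ by a class in $H^2(\pi;Z(\Phi))$. This class lifts to $H^2(\pi;Z(\widetilde\Phi))$ because $H^3(\pi;C)=0$. So we can choose $\widetilde\Gamma$ with $\widetilde\Gamma/C=\Gamma$. Lift $y$ to $\widetilde\Gamma$ and compose $\theta$ with the projection. Flat full frames project to flat full frames.

By Section \ref{known}, $|\widetilde\Phi|\leq30^{-k}|M|^2$. We may thus assume that $\Phi=\widetilde S^k$ and $Z=Z(\Phi)$, no longer requiring quasi-minimality, and it is enough to prove that
\begin{equation}\label{goal}
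|\Phi|\Prob(ey\text{ is flat and full})\geq1/30 .
\end{equation}

An invariant irreducible representation of $\Phi$ is a tensor product determined by its first factor. By Lemmas \ref{char}(a) and \ref{zeta}, $|\Phi|\Prob(ey\text{ is flat})\geq3/4$.

Pass to the covering $W^*$ of Lemma \ref{shap}, with $Q_1=\widetilde S$. Call a splitting $s^*$ {\it good} if the automorphisms of $S$ induced by $s^*(\pi^*)$ include all inner automorphisms. Call $s$, and the corresponding flat frame, good if $s^*$ is good. The genus of $W^*$ is at least $3$. For a random frame over $W^*$, Lemmas \ref{char} and \ref{zeta} together with $(*)$ give
$$|\widetilde S|\Prob(\text{flat and good})\geq\frac{53}{90}-\frac12=\frac4{45},\qquad
|\widetilde S|\Prob(\text{flat})\leq\frac54 .$$
Thus at least $16/225$ of the admissible splittings over $W^*$ are good. By Lemma \ref{shap} the same holds over $W$, and so
\begin{equation}\label{good}
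|\Phi|\Prob(ey\text{ is flat and good})\geq\frac34\cdot\frac{16}{225}=\frac4{75}.
\end{equation}

Suppose that a good flat frame lies in $K\in\mathcal K$. Then $K\supset Z$, since otherwise $\Phi=(K\cap\Phi)Z$ and $\Phi=[\Phi,\Phi]\subset K$. Consider the proper subgroup $D=(K\cap\Phi)/Z$ of $S^k$. By goodness its first projection is normal in $S$. Since $K$ is transitive on the factors, either $D=1$ or all projections of $D$ are onto.

By (i) and (ii), the probability that $ey$ lies in some $K$ with $D=1$ is at most $|M|^{d-2g}\leq|M|^{-4}\leq10^{-5}/|\Phi|$.

In the second case $k\geq2$. By Scott's lemma \cite{Sc}, $D$ is a product of full diagonal subgroups over the blocks of a partition of $\{1,\dots,k\}$. This partition is $\Gamma$-invariant. So it is determined by the block containing $1$, and it has $l\leq k/2$ blocks. Each partition gives at most $|\Aut S|^{k-l}\leq|S|^{2(k-l)}$ groups $D$, all of index $|S|^{k-l}$ in $S^k$. The group $D$ is not normal in $S^k$, so $K$ is the preimage of its normalizer in $\Gamma/Z$ and is determined by $D$. By (i), the probability that $ey$ lies in some $K$ of this kind is at most
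$$2^{k-1}\max_{l\leq k/2}|S|^{(2-2g)(k-l)}\leq2^{k-1}|M|^{-2}\leq\frac{2^{k-1}}{30^k|\Phi|}\leq\frac1{450\,|\Phi|}.$$
Since $4/75-10^{-5}-1/450>1/30$, Formula (\ref{good}) implies (\ref{goal}). This completes the proof of Lemma \ref{key}. \qed

\section{Fibrations without sections}

In Sections \ref{grp} and \ref{pt3} we fix $d\geq2$ and take $g=d$, $m=0$.

\subsection{A group with $d$ generators}\label{grp}
Let $X=2^{1+8}_+$ be the central product of four dihedral groups of order $8$. Its unique faithful irreducible representation is real and has dimension $16$, and we view $X$ as a subgroup of $O(16)$. Its center is $\{\pm1\}$, and its other elements have trace zero. Let $C$ be the normalizer of $X$ in $O(16)$. Every automorphism of $X$ is induced by an orthogonal matrix, unique up to sign. So $C/\{\pm1\}=\Aut X$.

The group $O=C/X$ is the full orthogonal group of the quadratic space $M=X/\{\pm1\}=\FF_2^8$. It acts irreducibly on $M$ and has two generators \cite{DVL}. By a theorem of Griess \cite{Gr}, the extension
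\begin{equation}\label{griess}
1\to M\to C/\{\pm1\}\to O\to1
\end{equation}
does not split.

Fix an epimorphism from the free group $F_d$ of rank $d$ onto $O$. Let $\Lambda$ be the finite set of all its lifts $\varphi:F_d\to C$. Together they define a homomorphism $F_d\to C^\Lambda$, whose image we denote by $G_1$. Fix $\varphi_0\in\Lambda$. For $\varphi\in\Lambda$, the formula $\delta_\varphi(f)=\pm\varphi(f)\varphi_0(f)^{-1}$ defines a cocycle $\delta_\varphi:F_d\to M$, and all $|M|^d$ cocycles arise in this way. These cocycles give a homomorphism $F_d\to M^\Lambda\rtimes O$. Its image $G_0$ is the quotient of $G_1$ by the subgroup $\Psi$ of elements whose coordinates lie in $X$ and agree up to sign. Put $z=(-1,\dots,-1)\in C^\Lambda$.

\begin{lemma}\label{ex}
{\rm (a)} The element $z$ lies in $[\Psi,\Psi]$.

{\rm (b)} If the entries of $y\in G_1^{2d}$ generate $G_1$ modulo $\Psi$, then $r(y)\neq z$.
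\end{lemma}

\begin{proof}
(a) The $O$-module $M^\Lambda$ is semisimple, so it has an equivariant projection onto $V=G_0\cap M^\Lambda$. This projection induces an isomorphism $G_0\to V\rtimes O$. Thus $G_0\to O$ splits. The coordinate $\varphi_0$ maps $\Psi$ onto a submodule of $M$. If this submodule were zero, then $\varphi_0$ would induce a homomorphism $G_0\to C/\{\pm1\}$ over $O$, and (\ref{griess}) would split. So $\Psi$ maps onto $M$. Take two elements of $\Psi$ whose $\varphi_0$-coordinates do not commute. Their commutator is $z$.

(b) Suppose that $r(y)=z$, and let $y_\varphi\in C^{2d}$ be the coordinates of $y$. For $e\in X^{2d}$, the element $r(ey_{\varphi_0})\in X$ depends only on the image of $e$ in $M^{2d}$. Let $A\subset M^{2d}$ be the set where this element is $\pm1$, and write there
$$r(ey_{\varphi_0})=-(-1)^{q(e)},\qquad q(e)\in\FF_2 .$$
By (\ref{expand}), $A$ is a linear subspace. By Lemma \ref{char}(a) for $Q=M$, we have $|A|=|M|^{2d-1}$.

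The function $q$ is a quadratic form. Indeed, we can identify $X$ with $M\times\FF_2$ so that the product is $(v,t)(v',t')=(v+v',t+t'+B(v,v'))$ with $B$ bilinear. Inversion and automorphisms change $v$ linearly and add to $t$ a quadratic function of $v$. So $q$ has degree at most $2$ by (\ref{expand}), and $q(0)=0$.

Up to signs of entries, $y_\varphi=e_\varphi y_{\varphi_0}$, where $e_\varphi\in M^{2d}$ lists the values of $\delta_\varphi$ on the entries of $y$. The cocycles $\delta_\varphi$ factor through $G_0$, which is generated by these entries. Hence the vectors $e_\varphi$ form a subspace $L$ of order $|M|^d$. Since $r(y_\varphi)=-1$ for all $\varphi$, we have $L\subset A$ and $q|_L=0$.

For $a,b\in C$ and random $\alpha,\beta\in X$, Formulas (\ref{schur}) show that the mean of the matrix $[\alpha a,\beta b]$ is the scalar $16^{-2}=|M|^{-1}$. So the mean of $r(ey_{\varphi_0})$ is the scalar $|M|^{-d}$. Taking traces, we obtain
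\begin{equation}\label{gauss}
\sum_{e\in A}(-1)^{q(e)}=-|M|^d .
\end{equation}
Let $R$ be the radical of the bilinear form associated with $q$. The square of the nonzero sum (\ref{gauss}) equals $|A|\,|R|$, so $|R|=|M|$. Therefore $|L^\perp|=|A|\,|L\cap R|/|L|\leq|L|$. Since $L\subset L^\perp$, we get $L^\perp=L$. The sum of $(-1)^q$ over a coset of $L$ outside $L^\perp$ is zero. Hence the left-hand side of (\ref{gauss}) equals $|L|>0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{t3}}\label{pt3}
Let $\widetilde\pi$ be the group with generators $a_1,b_1,\dots,a_d,b_d$ and relations saying that $w=\prod_i[a_i,b_i]$ is central. The element $w$ has infinite order, and $\widetilde\pi/\langle w\rangle=\pi$. Define $\psi:\widetilde\pi\to G_1$ by sending $a_1,\dots,a_d$ to the generators of $G_1$ and all $b_i$ to $1$. Through $\psi$, the group $\widetilde\pi$ acts on $\Psi$. The element $zw$ is central in $\Psi\rtimes\widetilde\pi$, and
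$$\pi'=(\Psi\rtimes\widetilde\pi)/\langle zw\rangle$$
is an extension of $\pi$ with kernel $\Psi$. Its monodromy group is a quotient of $G_1$.

The frame $y=(a_1,b_1,\dots,a_d,b_d)$ has $r(y)=z$ in $\pi'$. So $o=0$ by Lemma \ref{ex}(a). By (\ref{expand}), $r(ey)=r(e\psi(y))\,z$ for all $e\in\Psi^{2d}$, where $r(e\psi(y))\in\Psi$ is computed in $G_1$. The entries of $e\psi(y)$ generate $G_1$ modulo $\Psi$. By Lemma \ref{ex}(b), no frame is flat. \qed

\subsection{Dihedral fibers}\label{dih}
For every $g$ we construct an example with $m=1$ in which $\Phi$ is a finite dihedral group, $o=0$, and $s_\partial$ does not extend. Choose cyclic groups $A_\varepsilon$ of distinct odd prime orders, indexed by $\varepsilon\in\{\pm1\}^{2g}$. Let $v$ generate $A=\prod_\varepsilon A_\varepsilon$, and let $\Phi=A\rtimes\{\pm1\}$. The group $\pi$ is free on its first $2g$ standard generators. Let the $i$-th of them act on $A_\varepsilon$ by the sign $\varepsilon_i$ and trivially on $\{\pm1\}$. Put $\pi'=\Phi\rtimes\pi$ and $\gamma_1=vx_1$. Then $o=0$ because $v\in[\Phi,\Phi]$.

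Given a frame $y$, let $\varepsilon$ list the components in $\{\pm1\}$ of its first $2g$ entries. Then all entries of $y$ centralize $A_\varepsilon$. The $A_\varepsilon$-component is a homomorphism on the centralizer of $A_\varepsilon$ in $\pi'$, and it sends $r(y)$ to a generator of $A_\varepsilon$. So $y$ is not flat.

\section{Commutators and trivial bundles}

\subsection{Proof of Theorem \ref{t4}}
Take $g=d+1$ and $m=1$. Let $\psi:\pi\to G$ send the standard generators $a_1,\dots,a_g$ to a generating system of $G$, and send all $b_i$, hence also $x_1$, to $1$. Form $\Gamma=H\rtimes\pi$, where $\pi$ acts through $\psi$. The formula $\theta(hx)=h\psi(x)$ defines an epimorphism $\Gamma\to G$ whose kernel centralizes $H$. Given $h\in[G,H]$, put $\gamma_1=h^{-1}x_1$. Lemma \ref{key} provides a flat frame. Applying $\theta$ to it, we see that a conjugate of $h$ equals $\prod_{i=1}^{d+1}[\alpha_i\psi(a_i),\beta_i]$ with $\alpha_i,\beta_i\in H$. This proves the first claim.

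For the second claim, take $G_1$ and $z$ from Section \ref{grp} and a prime $\ell$ not dividing $|G_1|$. Let $I$ be the augmentation ideal of $\FF_\ell[G_1]$, and put $G=I\rtimes G_1$. This group has $d$ generators. Indeed, the first homology modulo $\ell$ of the kernel of $F_d\to G_1$ is that of the Cayley graph of $G_1$. By Maschke's theorem it is isomorphic to $\FF_\ell\oplus\FF_\ell[G_1]^{d-1}$, and so has $I$ as a quotient. Thus $F_d$ maps onto an extension of $G_1$ with kernel $I$, and this extension splits because the orders are coprime.

Put $v=|G_1|\cdot1-\sum_{h\in G_1}h\in I$. We have $vz\in[G,G]$, since $I=[I,G_1]$ and $z\in[G_1,G_1]$. Suppose that $vz$ is a product of $d$ commutators. Let $K\subset G_1$ be generated by the projections of their $2d$ entries. By Lemma \ref{ex}(b), there is a coset $Kh\neq K$. The sum of the coefficients over $Kh$ is a $K$-invariant linear form on $I$. It extends to a homomorphism $I\rtimes K\to\FF_\ell$ trivial on $K$. This homomorphism kills commutators, yet sends $vz$ to $-|K|\neq0$. This contradiction completes the proof. \qed

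\subsection{Trivial bundles}\label{free}
Let $E=W\times F$ and $m=1$. Then $s_\partial$ is given by a loop in $F$, and it extends exactly when the class of this loop is a product of $g$ commutators in $\Phi$. So the second part of Theorem \ref{t4} shows that the inequality $g>d(p)$ in Theorem \ref{t1} is sharp already for trivial bundles.

Finally, let $\Phi$ be free on $u,v$, let $g\geq3$, and let the loop represent $[u,v]^{2g}$. Here $d(p)\leq2$ and $o=0$, so all $T_N$ are positive by Theorem \ref{t2}. By a theorem of Culler \cite{Cu}, $[u,v]^n$ is not a product of fewer than $\lfloor n/2\rfloor+1$ commutators. Hence $s_\partial$ does not extend, and neither part of Theorem \ref{t1} holds for arbitrary finitely generated residually finite groups.

\end{document}
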